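# Every closed oriented six-manifold is dominated by a compact complex threefold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed oriented 6-manifold receives a map of positive degree from a compact complex threefold of Kodaira dimension $-\infty$. The degree can be taken to be one exactly when the manifold is almost complex. It follows that in every complex dimension $n\ge3$ there are compact complex manifolds with positive simplicial volume and Kodaira dimension $-\infty$. This answers a question of Zhang and Neofytidis–Zhang in the negative.

## 1. Introduction

A closed oriented manifold $X$ *dominates* $W$ if there is a map $X\to W$ of non-zero degree. The simplicial volumes then satisfy $\|X\|\ge\|W\|$. Zhang [Zh, Question 3.13] and Neofytidis–Zhang [NZ, Question 1.4(1)] asked:

> Does a compact complex $n$-fold with $\|X\|>0$ have Kodaira dimension $n$?

**Previous results.** The answer is yes for Kähler surfaces [PP] and Kähler threefolds [NZ]. For projective manifolds, [NZ] reduces it to conjectures of Kollár and Mumford. Min–Zheng–Zhu [MZZ] bound the simplicial volume of Kähler manifolds with nef canonical bundle. Recent preprints announce the required part of Kollár's conjecture [O1], and the global spherical shell conjecture [O2], which covers the remaining complex surfaces. Chen–Xiong–Zhang [CXZ] record the general statement as a conjecture, and ask whether $\operatorname{vol}(K_X)\ge c_n\|X\|$ for all compact complex $n$-folds.

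Behind the question lies Yau's problem: in real dimension at least six, does integrability impose any topological restriction on a closed almost complex manifold? A positive answer to the question above would give such a restriction. On the side of flexibility, Taubes [Ta] showed that every finitely presented group is the fundamental group of a compact complex threefold. His examples are $S^2$-bundles, so they have zero simplicial volume and dominate no aspherical manifold. Complex structures on $S^6$ were found recently [Al, En]. Fine–Panov [FP] proved that symplectic manifolds dominate all closed oriented manifolds of even dimension. Kähler manifolds do not: they dominate no real hyperbolic manifold of dimension greater than two [CT].

**New results.** A non-constant holomorphic map $f:\mathbb P^1\to X$ is a *free rational curve* if $H^1(f^*T_X(-1))=0$. Its deformations fill an open set, and $K_X$ has negative degree on them. Hence $K_X$ is not pseudoeffective and $\kappa(X)=-\infty$.

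**Theorem A.** *Let $W$ be a closed connected oriented smooth 6-manifold.*

1. *There is a compact connected complex threefold $X$ with a map $X\to W$ of positive degree.*
2. *There is such a threefold with a map of degree one if and only if $W$ admits an almost complex structure.*

*In both cases $X$ can be chosen to contain a free rational curve.*

In particular, every closed oriented real hyperbolic 6-manifold is dominated by a complex threefold.

**Corollary B.** *For every $n\ge3$ there is a compact complex $n$-fold with $\|X\|>0$ and $\kappa(X)=-\infty$. It carries a Hermitian metric of positive Chern scalar curvature.*

So the questions of [Zh, NZ] and [CXZ] above have negative answers. The last assertion contrasts with the vanishing of simplicial volume under positive Riemannian scalar curvature, announced in [O3]. Theorem A does not solve Yau's problem, since $X$ need not be diffeomorphic to $W$. None of [O1, O2, O3] is used below.

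**Method.** We first dominate $W$ by a surface bundle $X_0$ over a parallelizable 4-manifold (§2). Stretching the base makes an almost complex structure on $X_0$ nearly integrable. The obstruction to correcting it is detected by holomorphic curves close to the fibres (§3). We cancel the obstruction by replacing tubes around many such curves with "plugs" built from $SL_2(\mathbb C)$ (§§4–7). The plugs map back to the tubes, which gives a degree-one map to $X_0$.

Cancelling an integrability tensor by many small surgeries is Taubes's idea [Ta]. Our surgery is a higher-genus relative of the conifold transition [Fr] and of the Donaldson–Friedman construction [DF]. The plugs start from Guillot's compactified quotients of $SL_2(\mathbb C)$ [Gu]; see also [Me]. The local models go back to Blanchard and Sommese [So], and §3 is a form of the Penrose transform.

**Conventions.** For an almost complex structure $J$, put $T=T^{1,0}$. Define $\bar\partial$ on $\Omega^{0,q}(T)$ using $\bar\partial_{\bar v}v'=[\bar v,v']^{1,0}$. The Nijenhuis tensor is $\operatorname{Nij}_J(\bar v,\bar v')=[\bar v,\bar v']^{1,0}$. The Jacobi identity gives the Bianchi identity $\bar\partial\operatorname{Nij}_J=0$.

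The graph of a small $\mu\in\Omega^{0,1}(T)$ is the $(0,1)$-bundle of a new structure. After identifying bundles by projection, its Nijenhuis tensor is
$$\operatorname{Nij}(\mu)=\operatorname{Nij}_J+\bar\partial\mu+\mathcal Q(\mu),\tag{1}$$
where $\mathcal Q$ is a polynomial in $\mu,\nabla\mu$ without constant or linear terms. We write $F=\Omega^1\otimes K$ for the Serre dual of $T$. Estimates of tensors written $O(\cdot)$ include all derivatives, and $A$ denotes a constant.

## 2. Reduction to a gluing theorem

A *model* is a triple $(C,N,\iota)$, where:

- $C$ is a compact Riemann surface of genus $g\ge2$;
- $N$ is a stable rank-two bundle on $C$ of degree $2d$, with $d\ge5g$ an integer;
- $\iota:\mathbb R^4\to H^0(C,N)$ is real-linear, and $x\mapsto\iota(x)(c)$ is an isomorphism $\mathbb R^4\to N_c$ for every $c\in C$.

**Theorem C.** *Let $X_0\to M$ be an oriented surface bundle over a closed connected oriented parallelizable 4-manifold. Suppose its fibres carry a smooth family of models. Then there is a compact connected complex threefold $X$, containing a free rational curve, with a degree-one map $X\to X_0$.*

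In this section we deduce Theorem A and Corollary B from Theorem C.

**Lemma 2.1.** *An oriented surface bundle $X_0\to M$ of genus $g\ge2$ carries a smooth family of models if:*

*(a) it has a section along which the vertical tangent bundle is trivial;*

*(b) there is a homomorphism from $\pi_1X_0$ to the free group $F_2$ which is surjective on the fibre group.*

*Proof.* Choose complex structures on the fibres $C_x$. Let $o(x)$ be the section, $d=5g$, and $L_x=\mathcal O(d\cdot o(x))$. The leading coefficient map $H^0(L_x)\to(T_{o(x)}C_x)^{\otimes d}$ is onto. By (a), there is a smooth family of sections $s_1$ of $L_x$ not vanishing at $o(x)$. The sections $s_0=1$ and $s_1$ have no common zero. Therefore
$$\iota(a,b)=(as_0+\bar bs_1,\ bs_0-\bar as_1),\qquad (a,b)\in\mathbb C^2=\mathbb R^4,$$
trivializes $L_x\oplus L_x$ over $\mathbb R$.

Take a smooth path of representations $F_2\to SU(2)$, trivial at $t=0$ and irreducible for $t>0$. By (b) it gives flat bundles $E_t$ on $X_0$, stable on every fibre for $t>0$. The spaces $H^0(C_x,L_x\otimes E_t)$ form a vector bundle over $M\times[0,1]$, since $H^1$ vanishes. So $\iota$ extends. Take $N=L\otimes E_t$ for small $t>0$. ∎

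*Proof of Corollary B.* Let $\Sigma$ have genus two. The manifold $M=(\Sigma\times\Sigma)\,\#\,2(S^1\times S^3)$ is stably parallelizable with Euler characteristic zero, hence parallelizable. Apply Lemma 2.1 and Theorem C to $M\times\Sigma$. The resulting $X$ dominates $\Sigma^3$. Thus $X\times\Sigma^{n-3}$ has positive simplicial volume [Gr] and contains a free rational curve. A compact complex manifold whose canonical bundle is not pseudoeffective has a metric of positive Chern scalar curvature [Ya]. ∎

**Lemma 2.2.** *There is a map $W'\to W$ of some degree $k>0$, where $W'$ is a closed oriented 6-manifold whose tangent bundle is stably isomorphic to a complex line bundle. If $W$ is almost complex, one can take $k=1$.*

*Proof.* The first claim holds because framed bordism and homology agree rationally.

Let $W$ be almost complex. Take its connected sum with copies of $\pm\mathbb P^3$, as stably complex manifolds, to make the Todd genus $c_1c_2/24$ zero. Represent $-c_2$ by a connected embedded oriented surface $S$. Then $c_1\cdot S=0$.

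Stable complex structures on an oriented bundle over $S$ are classified by $c_1$. So we may assume that near $S$ the structure is that of the total space of a holomorphic vector bundle over $S$. Let $p:W'\to W\#(\pm\mathbb P^3)\#\cdots$ be the blow-up along $S$, with exceptional divisor $E$. The blow-up formula [GH, Ch. 4, §6], which is local near $S$, gives
$$c_2(W')=p^*(c_2+[S])-p^*c_1\cdot E=0.$$
The stable bundle $TW'-\det TW'$ has $c_1=c_2=0$, so it is spin with $p_1/2=0$. It is trivial as a real stable bundle, since $B\mathrm{String}$ is 7-connected. ∎

**Lemma 2.3.** *With $k$ as above, there is a degree-$k$ map $X_0\to W$, where $X_0\to M$ satisfies the hypotheses of Lemma 2.1 and $M^4$ is closed, connected and parallelizable.*

*Proof.* Let $\mathcal M$ be the moduli space of compact connected oriented surfaces with one parametrized boundary circle and a map to $W$ sending the boundary to the base point. Put $\mathbf T=MTSO(2)\wedge W_+$. Galatius and Randal-Williams [GRW, Theorems A, B and §1.1] prove that $\mathcal M$ is a homotopy commutative monoid, and that the Pontryagin–Thom map induces
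$$H_*(\mathcal M)[\pi_0\mathcal M^{-1}]\cong H_*(\Omega^\infty\mathbf T).$$
This needs no hypothesis on $\pi_1W$. Localization is exact, so the Atiyah–Hirzebruch spectral sequence gives the same isomorphism in framed bordism.

Capping off the fibres with discs, a map $M^4\to\mathcal M$ gives a surface bundle $X_0\to M$ and a map $X_0\to W$. The homomorphism
$$\Omega_4^{\rm fr}(\Omega^\infty\mathbf T)\to\pi_4\mathbf T\to H_4(\mathbf T)=H_6(W)$$
sends its class to the image of $[X_0]$. This homomorphism is unaffected by translations in $\Omega^\infty\mathbf T$.

Lemma 2.2 provides a map $S^4\to\Omega^\infty\mathbf T$ with image $k[W]$. After a translation, its framed bordism class comes from a stably framed $M$ mapping to one component of $\mathcal M$. Connected sums make $M$ connected. Its Euler characteristic is even, so further sums with $S^1\times S^3$ or $S^2\times S^2$ make it zero. Then $M$ is parallelizable.

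The capping discs give (a). Finally take the fibrewise connected sum with a fixed genus-two surface $\Sigma$, mapped constantly to $W$. Collapsing onto $\Sigma$ and composing with a surjection $\pi_1\Sigma\to F_2$ gives (b). ∎

*Proof of Theorem A.* Existence follows from the three lemmas and Theorem C. Conversely, let $f:X\to W$ have degree one, with $X$ complex. On a closed oriented 6-manifold, $Sq^2:H^4\to H^6$ is multiplication by $w_2$. Naturality gives $w_2(W)=f_!w_2(X)$, which is the reduction of $f_!c_1(X)$. An oriented 6-manifold whose $w_2$ has an integral lift is almost complex [Wa]. ∎

The rest of the paper proves Theorem C.

## 3. Curves detect the obstructions

Fix a model and let $\mathcal N$ be the total space of $N$. The map $\iota$ identifies $\mathcal N$ smoothly with $\mathbb R^4\times C$. The group $H^0(N)\supset\mathbb R^4$ acts holomorphically on $\mathcal N$ by translations. We use local coordinates $z$ on $C$ and $w=(w_1,w_2)$ on the fibres.

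Choose a line bundle $P$ with $P^2=T_C\otimes\det N$. Then $\deg P=d-g+1$, the bundle $K_{\mathcal N}$ is the pull-back of $P^{-2}$, and $H^1(N)=H^1(P)=0$.

On each curve $\{x\}\times C$ the bundle $F$ is $(K_C\oplus N^*)\otimes P^{-2}$, which has no holomorphic sections. So $\bar\partial$ on this curve has a left inverse, bounded on $L^1$. For every ball $B\subset\mathbb R^4$ and distributional section $u$ of $F$, this gives
$$\|u\|_{L^1(B\times C)}\le A\|\bar\partial u\|_{L^1(B\times C)}.\tag{2}$$
In particular $H^0(\mathcal N,F)=0$.

For $s\in H^0(N)$, pulling back one-forms gives $s^*:H^1(\mathcal N,F)\to H^1(C,K_C\otimes P^{-2})$. For $b\in H^0(P)$ define
$$\ell_{s,b}(\alpha)=\int_Cb^2\,s^*\alpha .$$

**Lemma 3.1.** *If $\ell_{s,b}(\alpha)=0$ for all $s,b$, then $\alpha=0$.*

*Proof.* We use Butler's theorem [Bu]: for semistable bundles $E_1,E_2$ on $C$ of slope greater than $2g$, the map $H^0(E_1)\otimes H^0(E_2)\to H^0(E_1\otimes E_2)$ is onto. In particular, the squares $b^2$ span $H^0(P^2)$.

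Let $\Omega_k$ be the bundle on $C$ of one-forms on $\mathcal N$ homogeneous of degree $k\ge0$. Locally these are $h\,dz+h_1dw_1+h_2dw_2$, with $h$ of degree $k$ and $h_i$ of degree $k-1$ in $w$. There is an exact sequence
$$0\to K_C\otimes N\otimes S^{k-1}N\to\Omega_k^*\otimes K_C\to S^kN\to0.$$
Pull-back by $s$ is a section $j(s)$ of the middle term, locally $j(s)=(s^k,\ ds\otimes s^{k-1})$. Let $\mathcal J$ be the span of all $j(s)m$ with $m\in H^0(P^2)$. We claim that
$$\mathcal J=H^0(\Omega_k^*\otimes K_C\otimes P^2).\tag{3}$$

By Butler's theorem, $\mathcal J$ surjects onto $H^0(S^kN\otimes P^2)$. This settles $k=0$. For $k\ge1$, let $H$ be a line bundle of degree $2g+1$. Take $f_1,f_2\in H^0(H)$, $v\in H^0(N\otimes H^{-1})$ and $n\in H^0(P^2\otimes H^{-1})$. Differentiate $j(s)f_2n$ with respect to $s$ in the direction $f_1v$, and subtract the same expression with $f_1,f_2$ exchanged. This shows that $\mathcal J$ contains
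$$\bigl(0,\ (f_2\,df_1-f_1\,df_2)\,v\otimes s^{k-1}n\bigr).$$
By Butler's theorem, the products $v\otimes s^{k-1}n$ span $H^0(G)$, where $G=N\otimes S^{k-1}N\otimes P^2\otimes H^{-2}$.

Since $H$ is very ample, the span of the Wronskians $f_2df_1-f_1df_2$ contains two sections of $K_C\otimes H^2$ without a common zero. They give
$$0\to G\otimes K_C^{-1}\otimes H^{-2}\to G\oplus G\to G\otimes K_C\otimes H^2\to0.$$
The first term is semistable of slope at least $3d-12g>2g-2$, so its $H^1$ vanishes. Hence $\mathcal J$ contains $H^0(G\otimes K_C\otimes H^2)$, which proves (3).

Taylor expansion along the zero section gives components $\alpha_k\in H^1(C,\Omega_k\otimes P^{-2})$ of $\alpha$, with $\ell_{ts,b}(\alpha)=\sum t^k\ell_{s,b}(\alpha_k)$. By (3) and Serre duality, every $\alpha_k$ vanishes. So each Fourier component, under the circle action, of a smooth representative of $\alpha$ is exact. The Fourier series converges locally smoothly, and by (2) the primitives of its partial sums converge. Thus $\alpha=0$. ∎

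Since $H^0(\mathcal N,F)=0$, we have
$$H^1(\mathcal N,F)^{\mathbb Z^4}=H^1(\mathcal N/\mathbb Z^4,F).$$
This space is finite-dimensional, because $\mathcal N/\mathbb Z^4$ is compact. A *cluster* is a finite set of pairs $(s_j,b_j)$ such that:

- the graphs of the $s_j$ are disjoint and lie in $B(0,1)\times C$;
- each $b_j$ has only simple zeros;
- the $\ell_{s_j,b_j}$ have no common kernel on $H^1(\mathcal N/\mathbb Z^4,F)$.

Clusters exist. Indeed, $\ell_{s,b}$ is holomorphic in $(s,b)$, so by Lemma 3.1 finitely many pairs with $s$ small satisfy the last condition. A generic perturbation gives the other two, since $N$ is globally generated of rank two and $P$ is very ample.

Clusters also persist under small deformations of the model. The sections extend because $H^1(N)=H^1(P)=0$. The last condition is open, because unit-norm harmonic forms on a convergent sequence of compact manifolds have a smoothly convergent subsequence.

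**Lemma 3.2.** *Let $a$ be a $\bar\partial$-closed $F$-valued $(0,1)$-current on $\mathcal N$ with uniformly locally $L^1$ coefficients. If the functionals of one cluster vanish on $[a]$, then $a=\bar\partial u$ with $u$ uniformly locally $L^1$.*

*Proof.* Fix $s,b$ and put $f(x)=\ell_{s+\iota(x),b}[a]$ for $x\in\mathbb R^4$. This is the pairing of $a$ with translates of a fixed smooth compactly supported closed form. So $f$ is bounded.

Let $\mathrm{ev}_c:\mathbb C^4\to N_c$ be the complex-linear extension of evaluation. The set $\Lambda=\bigcup_c\mathrm{ev}_c^*(N_c^*)$ is a closed algebraic cone in $(\mathbb C^4)^*$. It has no non-zero real point, since a real-valued complex-linear functional on $N_c$ is zero. Let $q$ be a homogeneous polynomial vanishing on $\Lambda$. Then $q(\partial_x)$ annihilates every holomorphic function of $\mathrm{ev}_c(x)$. Hence $q(\partial_x)^2$ annihilates the product of such a function with an affine function of $x$.

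Represent $[a]$ by a Čech cocycle on the preimage of a cover of $C$ by two Stein open sets. Then $f$ is a contour integral of such products, the affine factors coming from $d(s+\iota(x))$. So $q(\partial_x)^2f=0$ for all these $q$. The Fourier transform of $f$ is therefore supported at the origin, and $f$ is constant.

By Lemma 3.1, $[a]$ is invariant under $\mathbb R^4$. By the definition of a cluster, $[a]=0$. The bound on $u$ is (2). ∎

## 4. The plug

Let $N^\circ$ be the complement of the zero section in $\mathcal N$. Let $r$ be a Hermitian norm on $N$, and $\delta_\lambda$ the dilation by $\lambda\in\mathbb C^*$. A *cylindrical metric* is a dilation-invariant Hermitian metric on $N^\circ$. Locally it is comparable to $|dz|^2+|dw|^2/|w|^2$. Estimates on $N^\circ$ refer to this metric.

**Proposition 4.1.** *Let $b\in H^0(P)$ have only simple zeros. There is a compact connected complex threefold $Y$ with a smooth divisor $Q\cong\mathbb P(N)$ such that $V=Y\setminus Q$ has the following properties.*

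*(a) The end of $V$ is identified with $\{r\ge R\}\subset N^\circ$, and its complex structure there is given by $\mu_b+O(r^{-4})$. Here $\mu_b\in\Omega^{0,1}(N^\circ,T)$ is $\bar\partial$-closed and $\delta_\lambda^*\mu_b=\lambda^{-2}\mu_b$. The cylindrical metric is comparable to a metric on $T_Y(-\log Q)$, and $r^{-1}$ to the distance from $Q$.*

*(b) Let $\chi$ be a compactly supported cut-off equal to one near the zero section, and $\sigma=\bar\partial\chi\wedge\mu_b$. There is $c\ne0$ such that $\int\sigma\wedge\alpha=c\,\ell_{0,b}(\alpha)$ for all $\alpha\in H^1(\mathcal N,F)$.*

*(c) $H^2\bigl(Y,T_Y(-\log Q)(-Q)\bigr)=0$.*

*(d) $V$ contains a free rational curve, and the identification in (a) extends to a continuous map $V\to\mathcal N$.*

*The construction can be made smoothly in small families of $(C,N,P,b)$.*

*Proof.* **Construction.** Write $C=\Gamma\backslash\mathbb H^2$ with $\Gamma\subset SL_2(\mathbb R)$ acting freely. The bundle $\mathcal O(-1)$ on $\mathbb H^2\subset\mathbb P^1$ descends to a square root $K_C^{1/2}$. By Narasimhan–Seshadri [NS],
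$$N\cong K_C^{1/2}\otimes E\otimes P,$$
where $E$ is the flat bundle of an irreducible representation $e:\Gamma\to SU(2)$.

Compactify $SL_2(\mathbb C)$ to the quadric
$$\overline G=\{[U:y]\ :\ \det U=y^2\}\subset\mathbb P(M_2(\mathbb C)\oplus\mathbb C).$$
Let $\Gamma$ act by $U\mapsto\gamma Ue(\gamma)^{-1}$. The map $[U:y]\mapsto[UU^*]$ to the closed ball $\overline{\mathbb H^3}$ is proper and equivariant. So $\Gamma$ acts freely, properly and cocompactly on the preimage of $\overline{\mathbb H^3}\setminus\mathbb{RP}^1$. Call the quotient $Y_0$.

The divisor $\Delta=\{y=0\}$ in $Y_0$ consists of two ruled surfaces $Q^+$ and $Q^-$, from the upper and lower half-planes. We have $Q^+=\mathbb P(K_C^{1/2}\otimes E)$, with normal bundle dual to the tautological bundle.

Let $Y$ be the blow-up of $Y_0$ along the rulings of $Q^+$ over the zeros of $b$, and let $Q$ be the strict transform of $Q^+$. This twists the normal bundle by $P^{-1}$. So $Q=\mathbb P(N)$, with normal bundle dual to the tautological bundle of $N$.

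**(a)** The involution $y\mapsto-y$ lifts to $Y$ and fixes $Q$. Cover $Q$ by charts that linearize it. They give local holomorphic identifications $\Psi_\beta$ of the end of $N^\circ$ with the end of $V$. By parity, two of these differ by a vector field homogeneous of degree $-2$, up to $O(r^{-4})$.

Patch them with a partition of unity on $Q$. The resulting identification $\Psi$ satisfies $\Psi_\beta^{-1}\Psi=\mathrm{id}+\xi_\beta+O(r^{-4})$ in logarithmic coordinates, with $\xi_\beta$ smooth and homogeneous of degree $-2$. This gives (a), with $\mu_b=-\bar\partial\xi_\beta$.

**(b)** Let $a$ be a smooth representative of $\alpha$. On $\{r=1\}$ we have $\delta_t^*a=t^2(a_0+O(t))$ as $t\downarrow0$. Here
$$a_0=h(z)\,d\bar z\otimes dz\otimes(dz\wedge dw_1\wedge dw_2)$$
is given by the pull-back of $a$ to the zero section. Stokes' theorem and homogeneity give $\int\sigma\wedge a=\pm\int_{r=1}\mu_b\wedge a_0$. So it suffices to prove, on each fibre, that
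$$\int_{S^3}dz(\mu_b)\wedge dw_1\wedge dw_2=\pm4\pi^2b(z)^2.\tag{4}$$

By continuity we may assume $b(z)\ne0$. Write a rank-one matrix as having rows $zv$ and $v$, so that $w=b(z)v$. On $SL_2(\mathbb C)$ the functions $z_i=U_{1i}/U_{2i}$ satisfy
$$z_1-z_2=\frac1{U_{21}U_{22}}.$$
On $\{w_i\ne0\}$ they have expansions $z_i=z+h_i+O(r^{-4})$, with $h_i$ homogeneous of degree $-2$. They are holomorphic, so $\bar\partial h_i=-dz(\mu_b)$. Also $h_1-h_2=1/(v_1v_2)=b^2/(w_1w_2)$. On the fibre $\mathbb C^2\setminus0$, the form $dz(\mu_b)$ therefore represents the Čech class $\pm b^2/(w_1w_2)$. The residue formula gives (4).

**(c)** We proceed in four steps. Let $\mathbb E=\operatorname{End}_0E$, regarded as a flat unitary bundle on any quotient by $\Gamma$.

*Step 1: $H^2(Y_0,\mathbb E)=0$.* Forgetting $y$ makes $Y_0$ a branched double cover of a quotient $Z$ of an open subset of $\mathbb P^3$. The direct image of $\mathcal O$ is $\mathcal O\oplus\mathcal O(-1)$. Regard the two rows of $U$ as quaternions. The fibration $\mathbb P^3\to S^4$ then identifies $Z$ with the twistor space of
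$$M_e=\Gamma\backslash(S^4\setminus\mathbb{RP}^1)=\Gamma\backslash(\mathbb H^2\times S^2).$$
The product metric on $M_e$ is conformally flat and scalar-flat.

By Serre duality we need $H^1(Z,\mathbb E^*(-3))=H^1(Z,\mathbb E^*(-4))=0$. The Penrose transform [Hi] identifies these groups with, respectively, harmonic spinors and harmonic two-forms of one chirality on $M_e$, with coefficients in $\mathbb E^*$. The spinors are parallel by the Lichnerowicz formula, and hence vanish because $M_e$ is not Ricci-flat. The two-forms vanish because $M_e$ is an $S^2$-bundle over $C$, and the local system $\mathbb E^*$ on $C$ has $H^0=H^2=0$ by irreducibility.

*Step 2: $H^2(Y_0,T(-\log Q^+))=0$.* Right multiplication gives a map $\mathbb E\to T(-\log\Delta)$, which is an isomorphism off $\Delta$. In the chart
$$U=\begin{pmatrix}z\zeta+y^2&z\\ \zeta&1\end{pmatrix}$$
its image is generated by
$$\partial_\zeta,\qquad 2\zeta\partial_\zeta+y\partial_y,\qquad y^2\partial_z-\zeta^2\partial_\zeta-\zeta y\partial_y .$$
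Equivalently, it is generated by $\partial_\zeta$, $y\partial_y$ and $y^2\partial_z$. So the cokernel is an extension of two line bundles on $\Delta$, of degrees $0$ and $-1$ on the rulings. The quotient $T(-\log Q^+)/T(-\log\Delta)$ is a line bundle on $Q^-$ of degree $1$ on the rulings. All three have $H^2=0$, so Step 1 gives the claim.

*Step 3: $H^2(Y,T(-\log Q))=0$.* On a non-trivial fibre of $Y\to Y_0$, the bundle $T(-\log Q)$ has a filtration with quotients of degrees $1,0,-1$. The conormal bundle of that fibre is $\mathcal O\oplus\mathcal O(1)$. So the higher direct images vanish, by the theorem on formal functions. The direct image is the subsheaf of $T(-\log Q^+)$ of fields tangent to the centres of the blow-up. The quotient by this subsheaf is a sum of copies of $\mathcal O_{\mathbb P^1}$, which has $H^1=0$. Now apply Step 2.

*Step 4: $H^1(Y,T(-\log Q))\to H^1(Q,T(-\log Q)|_Q)$ is onto.* The target is the space of first-order deformations of $Q$ with its normal bundle, or equivalently of $(C,N)$. Each is tangent to a smooth family $(C_t,N_t)$. The data $P,b$ extend over that family, since $H^1(P)=0$. Uniformization and the Narasimhan–Seshadri correspondence depend smoothly on parameters. Our construction thus gives a smooth family $(Y_t,Q_t)$, whose Kodaira–Spencer class is the required lift.

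Steps 3 and 4 imply (c).

**(d)** A ruling of $Q^-$ has normal bundle $\mathcal O\oplus\mathcal O(1)$, so it is free. The defining $\Gamma$-cover gives a homomorphism $\pi_1V\to\Gamma$ that extends the isomorphism on the end. Since $\mathcal N$ is a $K(\Gamma,1)$, the required map exists. ∎

We also need to vary the coefficient of $\mu_b$. For $|m-1|\le\frac12$ or $m=-1$, choose a diffeomorphism of $V$ equal to $\delta_{\sqrt m}$ near infinity, smoothly in $m$. Push the complex structure forward by it and call the result $V_m$. After enlarging $R$, the structure on its end is
$$m\mu_b+O(r^{-4}).\tag{5}$$

**Lemma 4.2.** *Let $\psi\in\Omega^{0,1}(T)$ be smooth near the zero section of $\mathcal N$. There is a smooth vector field $\xi$, supported in a prescribed tube, such that $\psi-\bar\partial\xi=O(1)$ in the cylindrical metric as $r\to0$. It depends linearly and continuously on $\psi$.*

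*Proof.* Only the component $d\bar z\otimes\partial_w$ can be unbounded, and it is $O(1)$ if it vanishes at $w=0$. Its value there lies in $\Omega^{0,1}(C,N)$ and is exact, since $H^1(N)=0$. Extend a primitive to the tube. ∎

## 5. The approximate complex structure

Let $\tau>0$ be small and put $\varepsilon=\tau^4$. All constants below are independent of $\tau$.

### 5.1 Stretching the base

Choose a frame on $M$, the metric $g_M$ making it orthonormal, and a horizontal distribution on $X_0$. At $c\in C_x$, give the horizontal space the complex structure of $T_xM=\mathbb R^4\cong(N_x)_c$. Together with the structures on the fibres, this defines an almost complex structure on $X_0$. Reversing one frame vector if necessary, we may assume it induces the given orientation.

Give $M$ the metric $\varepsilon^{-2}g_M$, and keep the fibre metrics fixed. Over a ball of any fixed radius about $p\in M$, the almost complex structure then differs by $O(\varepsilon)$ from that of the model $\mathcal N_p$. Choose a maximal 20-separated net in $M$. For each net point $p$, modify the structure by $O(\varepsilon)$ over $B(p,5)$ so that it equals the model over $B(p,4)$. The result $J_0$ satisfies $\operatorname{Nij}_{J_0}=O(\varepsilon)$.

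Independently of $\tau$, cover $M$ by finitely many closed balls, each carrying a smooth family of clusters and of the associated plugs. Place one of these clusters at each net point. We obtain disjoint holomorphic curves $S_i\subset X_0$, $i\in I$, whose local data range over a compact family.

Translate $r$ and $\mu_b$ from the zero section to $S_i$, and call the translated form $\mu_i$. Take cut-offs $\chi_i$, equal to one near $S_i$ and supported in disjoint tubes of fixed radius inside the model regions. Put
$$\zeta_i=\chi_i\mu_i,\qquad\sigma_i=\bar\partial\chi_i\wedge\mu_i.$$

### 5.2 The linear estimate

We will use two kinds of almost Hermitian manifolds with a positive weight $\rho$. The first is $(X_0,J_0)$ with $\rho=1$. The second is the glued manifold $(X,J_t)$ of §5.4. In each case we average the metric to make it Hermitian. Inner products and adjoints use the measure $\rho\,d\mathrm{vol}$. Put
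$$\|\varphi\|_k=\|\rho^{1/2}\varphi\|_{C^{k,1/2}},$$
and define operators on $\Omega^{0,2}(T)$ and $\Omega^{0,3}(T)$ by
$$D_2\varphi=(\bar\partial\bar\partial^*+\bar\partial^*\bar\partial)\varphi+\sum_{i\in I}\langle\varphi,\sigma_i\rangle\sigma_i,\qquad D_3=\bar\partial\bar\partial^*.$$

**Proposition 5.1.** *In both cases, for small $\tau$ and $q=2,3$, the operator $D_q$ is invertible and $\|\varphi\|_{k+2}\le A_k\|D_q\varphi\|_k$. The constants are independent of $\tau$ and $t$.*

The proof is in §7. The case of $X_0$ is independent of the construction of $X$, and we use it now.

### 5.3 Balancing

The coefficients $m$ in (5) must stay away from zero. We arrange this by giving each curve a nearby twin with coefficient $-1$.

Let $S_i',\zeta_i',\sigma_i'$ be the translates of $S_i,\zeta_i,\sigma_i$ by $(\eta,0,0,0)\in\mathbb R^4$, with $\eta>0$ small. On $X_0$ solve
$$D_2\varphi=\sum(\sigma_i'-\sigma_i).$$
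Then $\varphi=O(\eta)$, because $D_2$ does not depend on $\eta$. Put $\beta=\bar\partial^*\varphi$ and $\lambda_i=\langle\varphi,\sigma_i\rangle$. Fix $\eta$, independently of $\tau$, so small that $|\lambda_i|\le\frac14$ and all the curves are disjoint from each other and from the supports of the $\sigma_i,\sigma_i'$.

Apply $\bar\partial$ to the equation. The forms $\sigma_i,\sigma_i'$ are closed, and $\bar\partial^2$ has coefficients $O(\varepsilon)$. So $D_3\bar\partial\varphi=O(\varepsilon)$, and hence $\bar\partial\varphi=O(\varepsilon)$. It follows that
$$\sum\bigl((1+\lambda_i)\sigma_i-\sigma_i'\bigr)+\bar\partial\beta=O(\varepsilon).$$

Fix $r_0>0$ so that the tubes $\{r\le r_0\}$ about all the curves are disjoint and miss those supports. For $t\in\mathbb C^I$ with $|t_i|\le\frac14$, put $m_i=1+\lambda_i+t_i$ and
$$\Theta=\sum(m_i\zeta_i-\zeta_i')+\beta-\bar\partial\xi.$$
Here $\xi$ is supported in the tubes and is supplied by Lemma 4.2, so that in the tube about each curve $S$,
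$$\Theta=m\mu_S+\Theta',\qquad\Theta'=O(1),\qquad\bar\partial\Theta'=O(\varepsilon)\tag{6}$$
in the cylindrical metric. The form $\mu_S$ is the translate of $\mu_b$ to $S$, and $m=m_i$ for $S_i$, while $m=-1$ for $S_i'$. The last estimate uses that smooth $T$-valued $(0,2)$-forms are cylindrically bounded. Away from the curves,
$$\bar\partial\Theta=\sum t_i\sigma_i+O(\varepsilon).\tag{7}$$

### 5.4 Inserting the plugs

Around each curve remove $\{r<R\tau\}$. Insert the core $V\setminus\{r>R\}$ of the corresponding plug, attaching it by $\delta_\tau$. This gives a closed connected manifold $X$. By Proposition 4.1(d), each core maps into the tube it replaced, relative to the boundary. So there is a degree-one map $X\to X_0$.

Give $X$ the following metric and weight, with fixed interpolations between the regions.

- Outside the $r_0$-tubes, use the metric of $X_0$ and $\rho=1$.
- On the necks $R\tau\le r\le r_0/2$, use the cylindrical metric and $\rho=r$.
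- On the cores, use a fixed extension of the cylindrical metric, and $\tau$ times a fixed positive extension of the function $r$ on $V$.

Then $\rho\ge\tau/A$, and all derivatives of $\log\rho$ are bounded.

Define $J_t$ on each core to be the structure of $V_m$. After dilation, (5) reads $\tau^2m\mu_S+\nu$ with $\nu=O(\tau^4r^{-4})$. On the rest of the tube define $J_t$, relative to $J_0$, by
$$\tau^2m\mu_S+\chi'\nu+\tau^2\chi''\Theta'.$$
The cut-off $\chi'$ is one for $r\le r_0/2$ and zero near $r_0$. The cut-off $\chi''$ is zero for $r\le2R\tau$ and one for $r\ge3R\tau$. Outside the tubes use $\tau^2\Theta$. On $X$ we replace $\sigma_i$ by its projection to the forms of the correct $J_t$-type, which changes it by $O(\tau^2)$.

The structure $\tau^2m\mu_S+\nu$ is integrable. So (1) and (6) give $\operatorname{Nij}_{J_t}=O(\tau^4r^{-2})$ on the necks. This includes the term $\tau^2\bar\partial\chi''\wedge\Theta'$, which is supported where $r$ is comparable to $\tau$. The tensor vanishes on the cores. Elsewhere, (1) and (7) show that it equals $\tau^2\sum t_i\sigma_i+O(\tau^4)$. Hence
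$$\operatorname{Nij}_{J_t}=\tau^2\sum t_i\sigma_i+\mathcal E_t,\qquad\|\mathcal E_t\|_1\le A\tau^{5/2}.\tag{8}$$

## 6. Proof of Theorem C

We work on $(X,J_t)$. Since $\rho\ge\tau/A$, for $\|\mu\|_2,\|\mu'\|_2\le\tau$ we have
$$\|\mathcal Q(\mu)-\mathcal Q(\mu')\|_1\le A\tau^{-1/2}(\|\mu\|_2+\|\mu'\|_2)\,\|\mu-\mu'\|_2.$$
By Proposition 5.1, (8) and the contraction principle, the equation
$$D_2\varphi=-\mathcal E_t-\mathcal Q(\bar\partial^*\varphi)$$
has a solution $\varphi_t$ with $\|\varphi_t\|_3\le A\tau^{5/2}$. It depends continuously on $t$, and is smooth by elliptic regularity. The form $\mu=\bar\partial^*\varphi_t$ has unweighted $C^{2,1/2}$ norm at most $A\tau^2$. By (1),
$$\operatorname{Nij}(\mu)+\bar\partial^*\bar\partial\varphi_t=\sum\bigl(\tau^2t_i-\langle\varphi_t,\sigma_i\rangle\bigr)\sigma_i.\tag{9}$$

Each coordinate of the continuous map $t\mapsto(\tau^{-2}\langle\varphi_t,\sigma_i\rangle)_{i\in I}$ is bounded by $A\tau^{1/2}$. For small $\tau$ this map sends the polydisc $\{|t_i|\le\frac14\}$ to itself. By Brouwer's theorem it has a fixed point, and there the right side of (9) vanishes.

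At this point put $\theta=\bar\partial\varphi_t$, so that $\operatorname{Nij}(\mu)=-\bar\partial^*\theta$. By the Bianchi identity, $\operatorname{Nij}(\mu)$ is closed for the $\bar\partial$-operator of the new structure. The coefficients of that operator differ from those of $\bar\partial$ by at most $A\tau^2$ in $C^{0,1/2}$. Therefore
$$\|\theta\|_2\le A\|D_3\theta\|_0=A\|\bar\partial\operatorname{Nij}(\mu)\|_0\le A'\tau^2\|\operatorname{Nij}(\mu)\|_1\le A''\tau^2\|\theta\|_2.$$
For small $\tau$ this forces $\theta=0$, so $\operatorname{Nij}(\mu)=0$. By the Newlander–Nirenberg theorem, $X$ is a complex manifold.

We may assume $R$ was chosen so that each core contains the rational curve of Proposition 4.1(d) in its interior. The new structure differs there from that of $V_m$ by at most $A\tau^2$ in $C^{2,1/2}$. The linearized Cauchy–Riemann operator of the curve is onto, also after twisting by $\mathcal O(-1)$. By the implicit function theorem the curve persists and remains free. This proves Theorem C, given Proposition 5.1. ∎

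## 7. Proof of the linear estimate

### 7.1 A general lemma

Our manifolds have uniformly bounded geometry. A ball of radius $s$ has volume at most $A(1+s)^5$: the stretched base has growth of order four, and there are boundedly many necks per net point.

Put $\mathcal D=(\bar\partial,\bar\partial^*,(\langle\cdot,\sigma_i\rangle)_i)$ in degree two and $\mathcal D=\bar\partial^*$ in degree three. Then $D_q=\mathcal D^*\mathcal D$. Conjugating by $\rho^{1/2}$ removes the weight and leaves bounded coefficients. Let $\|\cdot\|_{\rm ul}$ be the supremum of the $L^2$ norms over unit balls. On the components indexed by $I$, use the $\ell^\infty$ norm for $\|\cdot\|_{\rm ul}$ and the $\ell^2$ norm for $\|\cdot\|_{L^2}$.

**Lemma 7.1.** *The following hold on complete manifolds with these bounds, with uniform constants.*

*(a) On a compact manifold, an estimate $\|\varphi\|_{\rm ul}\le A\|\mathcal D\varphi\|_{\rm ul}$ for all $\varphi$ implies $\|\varphi\|_{L^2}\le A'\|\mathcal D\varphi\|_{L^2}$.*

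*(b) If this $L^2$ estimate holds for compactly supported forms, then $\|\varphi\|_{\rm ul}\le A''\|\mathcal D^*\mathcal D\varphi\|_{\rm ul}$ for all bounded smooth $\varphi$.*

*Proof.* Let $f=e^{-\gamma\operatorname{dist}(x,\cdot)}$, with $\gamma>0$ small. Let it act on the component $i$ by its value at a point of $\operatorname{supp}\sigma_i$. In either norm, $f\mathcal D\varphi$ and $f^{-1}\mathcal D(f^2\varphi)$ differ from $\mathcal D(f\varphi)$ by at most a constant times $\gamma\|f\varphi\|$.

For (a), apply the hypothesis to $f\varphi$ and absorb the error. This bounds $\|\varphi\|_{L^2(B(x,1))}$ by a constant times $\|f\mathcal D\varphi\|_{L^2}$. Square and sum over a net of points $x$, using polynomial growth.

For (b), absorbing the errors gives
$$\operatorname{Re}\langle\mathcal D^*\mathcal D\varphi,f^2\varphi\rangle\ge\tfrac12\|\mathcal D(f\varphi)\|_{L^2}^2.$$
So $\|f\varphi\|_{L^2}$ is bounded by a constant times $\|f\mathcal D^*\mathcal D\varphi\|_{L^2}$. Use polynomial growth again. ∎

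The operators $D_q$ are elliptic and self-adjoint. By Lemma 7.1 and the Schauder estimates, Proposition 5.1 follows once we prove
$$\|\varphi\|_{\rm ul}\le A\|\mathcal D\varphi\|_{\rm ul}\tag{10}$$
uniformly for small $\tau$.

### 7.2 Passing to a limit

Suppose (10) fails. Then there are $\tau_n\to0$, parameters $t_n$, and forms $\varphi_n$ with $\|\varphi_n\|_{\rm ul}=1$ and $\|\mathcal D\varphi_n\|_{\rm ul}\to0$. Choose points $x_n$ where the norm is nearly attained. Pass to a pointed subsequential limit, rescaling $\rho$ by constants. There are three possible limits, all with integrable structure.

1. If $\rho(x_n)$ stays away from zero, the limit is a model $\mathcal N$ with the cluster curves and their twins removed. Near each curve the metric is cylindrical and $\rho=r$. For $X_0$ this is the only case, and no curves are removed.
2. If $\rho(x_n)\to0$ and $\rho(x_n)/\tau_n\to\infty$, the limit is $N^\circ$ with $\rho=r$.
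3. If $\rho(x_n)/\tau_n$ is bounded, the limit is a plug $V_m\cong V$, with $\rho$ comparable to $r$ on its end.

Elliptic estimates and Rellich's theorem give a smooth limit $\varphi\ne0$ with $\mathcal D\varphi=0$. Undoing the conjugation, $|\varphi|\le A\rho^{-1/2}$.

Define $a\in\Omega^{0,3-q}(F)$ by $\int\psi\wedge a=\langle\psi,\varphi\rangle$ for compactly supported $\psi$. Then
$$\bar\partial a=0,\qquad\bar\partial^*a=0,\qquad a=O(\rho^{1/2}),$$
where the adjoint now uses the weight $\rho^{-1}$. In case 1 with $q=2$, we also have $\int\sigma_i\wedge a=0$ for all $i$. We show that $a=0$.

### 7.3 Degree three

Here $a$ is a holomorphic section of $F$. In cases 1 and 2 it extends to $\mathcal N$ by Hartogs' theorem, and vanishes by (2). In case 3, $F$ is a sum of negative line bundles on each free rational curve. These curves fill an open set, so $a=0$.

This proves (10) for $q=3$. The resulting $L^2$ estimate passes to compactly supported forms on each limit. Lemma 7.1(b), in Serre dual form, now gives on every limit:
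$$u\in\Omega^{0,0}(F),\quad|u|\le A\rho^{1/2},\quad\bar\partial^*\bar\partial u=0\quad\Longrightarrow\quad u=0.\tag{11}$$

### 7.4 Degree two

By (11), it suffices to find $u$ with $\bar\partial u=a$ and $|u|\le A\rho^{1/2}$.

**Case 1.** Near a removed curve, the Euclidean coefficients of $a$ are bounded by $Ar^{-7/2}$. The curve has real codimension four, so $a$ is uniformly locally $L^1$ on $\mathcal N$.

We claim that $a$ is closed as a current across each curve. Let $\psi\in\Omega^{0,1}(T)$ be a test form supported in its tube. By Lemma 4.2 we may assume, without changing $\bar\partial\psi$, that $\psi$ is cylindrically bounded. Then, as $s\to0$,
$$\int_{r>s}\bar\partial\psi\wedge a=\pm\int_{r=s}\psi\wedge a=O(s^{1/2}),$$
which proves the claim.

By Proposition 4.1(b), the functionals of a cluster vanish on $[a]$. Lemma 3.2 gives $a=\bar\partial u$ with $u$ uniformly locally $L^1$. Interior estimates bound $u$ away from the curves.

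Near a curve write
$$u=(u_0\,dz+u_1\,dw_1+u_2\,dw_2)\otimes(dz\wedge dw_1\wedge dw_2).$$
The bound on $a$ gives the Euclidean bounds $|\bar\partial_wu_0|\le Ar^{-5/2}$ and $|\bar\partial_wu_j|\le Ar^{-7/2}$ for $j=1,2$. Apply the Bochner–Martinelli formula in $w$, with a cut-off. Its kernel has size $|w|^{-3}$, so
$$|u_0|\le Ar^{-3/2},\qquad|u_1|,|u_2|\le Ar^{-5/2}.$$
In the cylindrical metric this says $|u|\le Ar^{1/2}$.

**Case 2.** Let $\mathbf e=\sum w_j\partial_{w_j}$, and let $d\lambda^{(2)}$ be area measure on $\mathbb C$. Put
$$u=\frac1\pi\int_{\mathbb C^*}\frac{\delta_\lambda^*(i_{\bar{\mathbf e}}a)}{1-\lambda}\,\frac{d\lambda^{(2)}}{|\lambda|^2}.$$
The function $|\lambda|^{-3/2}|1-\lambda|^{-1}$ is integrable, so $|u|\le Ar^{1/2}$. Cartan's formula gives $\bar\partial\,\delta_\lambda^*(i_{\bar{\mathbf e}}a)=\bar\lambda\,\partial_{\bar\lambda}\delta_\lambda^*a$. The Cauchy–Pompeiu formula for $\lambda^{-1}\delta_\lambda^*a$ at $\lambda=1$ then gives $\bar\partial u=a$. The boundary terms at $0$ and $\infty$ vanish, since $\delta_\lambda^*a=O(|\lambda|^{1/2})$ at each point.

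**Case 3.** Let $y$ be a local equation of $Q$ in $Y$. Regard $a$ as having values in
$$F_{\log}=\Omega_Y^1(\log Q)\otimes K_Y(Q),$$
the Serre dual of $T_Y(-\log Q)(-Q)$. Its $d\bar y$-coefficient is bounded by $A|y|^{-3/2}$, and its other coefficients by $A|y|^{-1/2}$. So $a$ is integrable on $Y$.

Test forms with values in $T_Y(-\log Q)(-Q)$ have cylindrical size at most $A|y|$. The boundary term on $\{|y|=s\}$ is therefore $O(s^{1/2})$, and $a$ is a closed current. Proposition 4.1(c) gives $H^1(Y,F_{\log})=0$. Hence $a=\bar\partial u$ for a distribution $u$ that is smooth off $Q$.

Locally, take the Cauchy transform in $y$ of the $d\bar y$-coefficient of $a$. It is bounded by $A|y|^{-1/2}$. Its difference from $u$ is holomorphic in $y$, and so is bounded by Cauchy's formula. Thus $|u|\le A|y|^{-1/2}\le A'\rho^{1/2}$.

In every case (11) gives $a=0$, a contradiction. This proves Proposition 5.1, and completes the proofs of Theorems A and C and Corollary B. ∎
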